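\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\uk}{\underline k}
\newcommand{\out}{\operatorname{out}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Tk}{T_{\rm kin}}
\newcommand{\nin}{n_{\rm in}}

\begin{document}

\title[One-dimensional wave kinetic theory]{The Wave Kinetic Theory for the One-Dimensional MMT Equation up to Almost the Kinetic Time}
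\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional Majda--McLaughlin--Tabak equation
\[
i\partial_tu=|\nabla|^\sigma u+\alpha|u|^2u,\qquad \sigma\in(0,1)\cup(1,2],
\]
on a torus of length $L$, with Gaussian data and $\alpha=L^{-\gamma}$, $0<\gamma\le\frac13$. Earlier derivations of one-dimensional wave kinetic equations stop at time $\Tk^{2/3}$, where $\Tk\sim\alpha^{-2}$, because individual Feynman diagrams diverge beyond that time. We prove that these divergences cancel at every order. As a result, with high probability the solution stays smooth and almost bounded up to time $\Tk^{1-\epsilon}$, for every $\epsilon>0$. On this interval its spectrum follows the Taylor expansion of the wave kinetic equation to any fixed order, up to an error that is smaller than the first-order term by almost $t^{-1/2}$.

The proof treats interactions with a small frequency gap as a random potential and shows that the mean density responds only weakly to such a potential. The main tools are a cancellation at the earliest vertex of a diagram, the scaling symmetry of the dispersion relation, and a counting argument based on two disjoint branchings.
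\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave kinetic theory predicts that the spectrum of a weakly nonlinear random wave field obeys a closed equation of Boltzmann type on a slow time scale $\Tk$. For the cubic Schr\"odinger equation in dimension at least three, this is a theorem of Deng and Hani \cite{DH23a,DH23b,DH23c}. Much less is known in dimension one, which is the setting of the model introduced by Majda, McLaughlin and Tabak \cite{MMT97} to test the theory.

There is a concrete reason for this. Deng, Ionescu and Pusateri \cite{DIP25} found one-dimensional diagrams, which they call broken chains, whose size diverges for times larger than $\Tk^{2/3}$. They left open whether these diagrams cancel. The later results \cite{VW26,Lu26} stop at the same time. In this paper we show that the cancellation takes place at all orders, and we reach the time $\Tk^{1-\epsilon}$.

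We consider the MMT equation without derivatives in the nonlinearity,
\begin{equation}\label{MMT}\tag{MMT}
i\partial_tu=|\nabla|^\sigma u+\alpha|u|^2u,\qquad x\in\mathbb T_L=\R/L\Z .
\end{equation}
The sign of $\alpha$ plays no role. We write $u=L^{-1/2}\sum_{k\in\Z_L}u_ke^{2\pi ikx}$ with $\Z_L=L^{-1}\Z$, and $|\nabla|^\sigma$ is the multiplier $\omega(k)=|k|^\sigma$. For frequencies with $k_1-k_2+k_3=k_4$, and with $n_j=n(k_j)$, put
\begin{gather*}
\Omega=\omega(k_1)-\omega(k_2)+\omega(k_3)-\omega(k_4),\\
\Delta=n_1n_2n_3+n_1n_3n_4-n_2n_3n_4-n_1n_2n_4 .
\end{gather*}
In the variable $\tau=t/\Tk$, where $\Tk=(4\pi\alpha^2)^{-1}$, the wave kinetic equation is
\begin{equation}\label{WKE}\tag{WKE}
\partial_\tau n=\K(n),\qquad \K(n)(k_4)=\int\Delta\,\delta(\Omega)\,dk_1dk_3 .
\end{equation}
The operator $\K$ is nontrivial for $\sigma\in(0,1)$ and vanishes for $\sigma\in(1,2]$. The Taylor series of the solution with datum $n$ is $\sum_j\tau^j\K_j(n)/j!$, where
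\[
\K_0(n)=n,\qquad \K_{j+1}(n)=\mathrm d\K_j(n)[\K(n)]
\]
and $\mathrm d$ is the derivative with respect to $n$. These terms are well defined by Lemma \ref{lem:K}.

\subsection{Statement of the results}
Let $\nin\ge0$ be a Schwartz function and let $g_k$ be independent standard complex Gaussians. The initial data are
\begin{equation}\label{data}
u_k(0)=\sqrt{\nin(k)}\,g_k .
\end{equation}
We write $\|f\|_{\ell^1}=L^{-1}\sum_{k\in\Z_L}|f(k)|$.

\begin{theorem}\label{thm1}
Let $\sigma\in(0,1)\cup(1,2]$, $\gamma\in(0,\frac13]$ and $\alpha=L^{-\gamma}$. Fix $\epsilon\in(0,2\gamma)$, $\kappa>0$, $B\ge10$ and an integer $J\ge1$, and put
\[
T_*=L^{-\epsilon}\alpha^{-2}.
\]
For $L$ large there is an event $\mathcal G$, of probability at least $1-L^{-B}$, on which \eqref{MMT} with data \eqref{data} has a smooth solution on $[0,T_*]$ with $\sup_{t\le T_*}\|u(t)\|_{L^\infty}\le L^\kappa$. Moreover, for $1\le t\le T_*$ and $\tau=t/\Tk$,
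\begin{equation}\label{app1}
\Big\|\E\big[1_{\mathcal G}|u_k(t)|^2\big]-\sum_{j=0}^J\frac{\tau^j}{j!}\K_j(\nin)\Big\|_{\ell^1}\le L^\kappa\big(\tau^{J+1}+\tau t^{-1/2}\big),
\end{equation}
and
\begin{equation}\label{app2}
\sup_k\Big|\E\big[1_{\mathcal G}|u_k(t)|^2\big]-\nin(k)-\tau\K(\nin)(k)\Big|\le L^\kappa\tau\big(\tau^{1/2}+t^{-|1-\sigma|/2}\big).
\end{equation}
\end{theorem}

The main step is a statement about the perturbation series, which does not involve the size of $\alpha$. Let $W_m(t,k)$ be the coefficient of $\alpha^m$ in the formal expansion of $\E|u_k(t)|^2$.

\begin{theorem}\label{thm2}
Let $\sigma\in(0,1)\cup(1,2]$, $m\ge0$ and $\kappa>0$. For $1\le t\le L^{2/3}$ we have $\sup_k|W_m(t,k)|\le CL^\kappa t^{m/2}$. Moreover,
\[
\Big\|W_m(t)-\frac{(4\pi t)^{j}}{j!}\K_j(\nin)\Big\|_{\ell^1}\le CL^\kappa t^{(m-1)/2}\qquad\text{if }m=2j,
\]
and $\|W_m(t)\|_{\ell^1}\le CL^\kappa t^{(m-1)/2}$ if $m$ is odd. The constant $C$ does not depend on $L$ or $t$.
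\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $t\ge L^{0+}$, estimate \eqref{app2} is the approximation proved in \cite{Vas24,Lu26}, now valid up to $\alpha^{-2+}$. Estimate \eqref{app1} also detects the higher iterates of \eqref{WKE}. At $t=T_*$, about $\gamma/\epsilon$ terms of the series have powers of $\tau$ larger than the error.
\item By Theorem \ref{thm2}, at the kinetic time $t=\tau\Tk$ itself, the perturbation series converges term by term to the Taylor series of \eqref{WKE}. We do not control the sum of the series at that time.
\item We do not treat the quasilinear nonlinearity $|\nabla|^\beta(||\nabla|^\beta u|^2|\nabla|^\beta u)$, $\beta>0$, of \cite{Lu26}. Its frequency shift depends on $k$ and $t$, and so breaks the scaling symmetry that we use. The $\Tk^{2/3}$ barrier comes from one-dimensional counting and is already present for $\beta=0$. The condition $\gamma\le\frac13$ is used in comparing lattice sums with integrals.
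\end{enumerate}
\end{remark}

\subsection{Further relevant literature}
In higher dimensions the subject began with the equilibrium result \cite{LS11} and the onset result \cite{BGHS21}. Times $\Tk^{1-\epsilon}$ were reached in \cite{CG25,DH21}, and the kinetic time in \cite{DH23a,DH23b,DH23c}.

In dimension one, Vassilev \cite{Vas24} proved the first-order approximation for \eqref{MMT} up to time $\alpha^{-5/4+}$. Deng, Ionescu and Pusateri \cite{DIP25} constructed random gravity water waves up to the time that corresponds to $\alpha^{-4/3+}$, and observed that their method gives the same time for \eqref{MMT}. This time was then reached by Vassilev and Wu \cite{VW26} for the $\beta$-FPUT chain, and by L\"u \cite{Lu26} for the quasilinear MMT equation. The last paper is our starting point. For the well-posedness of \eqref{WKE} with $\sigma=\frac12$ we refer to \cite{GLZ}. We do not use it.

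\subsection{Ideas of proof}
Fix a time $T$ and put $\mu=T^{-1/2}$. The goal is to bound the term of order $m$ by $T^{m/2}$.

\subsubsection{Slow potentials}
An interaction with a frequency gap below $\mu$ describes the action of the slowly varying part of $|u|^2$ as a potential. We cut such a vertex into an emitter and a receiver, joined by a directed link. Small-gap vertices were cut in a related way in \cite{DH23b,DIP25}. The diagram then falls into components, and the links form a directed graph on them. If at least two links leave every set of components away from the root, Edmonds' theorem \cite{Edm73} gives two disjoint branchings. One of them solves the momentum constraints and the other uses the resonance conditions. Together they give the bound $T^{m/2}$.

\subsubsection{Weak response of the density}
The divergences therefore come only from sets of components with a single outgoing link. The sum over such a set is a response of the mean density to a slow potential, and it has to be smaller than its individual terms by a factor $\mu$. The simplest instance is the cancellation of irregular chains in \cite{DH23a}.

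To prove the general case, we sum over the ways in which the earliest vertex is attached to the rest of the diagram. This produces a commutator or the collision factor $\Delta$. We then gain $\mu$ by counting, unless three legs of this vertex meet again at a second vertex. In that case we integrate by parts along the scaling vector field, which avoids any analysis of the subdiagrams on those legs. Only a bare collision survives. It acts by changing the spectrum according to \eqref{WKE}, which closes an induction on the order.

\subsubsection{The remainder}
Low frequencies of the error are controlled through the symplectic structure, so that no further diagrams are needed. High frequencies are controlled by an $L^2$ normal form, as in \cite[Section 10]{Lu26}.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains preliminaries. Section \ref{sec:graphs} sets up the expansion and states the main estimate. Section \ref{sec:est} collects counting estimates and bounds on the collision operator. The main estimate is proved in Section \ref{sec:cancel}, and Theorems \ref{thm2} and \ref{thm1} in Sections \ref{sec:thm2} and \ref{sec:thm1}. Throughout these sections $\sigma\in(0,1)$. The changes needed for $\sigma\in(1,2]$ are given in Section \ref{sec:convex}.

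\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Fix an even function $\chi\in C_c^\infty([-2,2])$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Throughout,
\[
1\le T\le L^{2/3},\qquad\mu=T^{-1/2},\qquad\chi_\mu=\chi(\cdot/\mu).
\]
We write $X\prec Y$, or $Y\succ X$, if $|X|\le C_\kappa L^\kappa Y$ for every $\kappa>0$, uniformly in $T$ and in all times and frequencies. A quantity is \emph{negligible} if it is $O(L^{-B})$ for every $B$. Constants may depend on the order of the expansion.

Let $\mathcal S_0$ be the space of bounded real functions on $\R$, smooth away from $0$, for which all the functions $\langle k\rangle^i(k\partial_k)^jn$ are bounded. A family $n=n_L\in\mathcal S_0$ is \emph{admissible} if it is supported in $|k|\prec1$ and $(k\partial_k)^jn\prec1$ for every $j\ge0$. Admissible families form a vector space. Hence an estimate for a polynomial in $n$ that holds for all admissible $n$ also holds for its derivatives in admissible directions.

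By a diagonal argument there is $D=D(L)\prec1$ such that
\begin{equation}\label{trunc}
n=\chi(\cdot/D)^2\,\nin
\end{equation}
is admissible and $\nin-n$ is negligible in every seminorm of $\mathcal S_0$.

Suppose that $f$ is supported in a ball of $\R^d$ of radius $\prec1$, and that $|\partial^jf|\prec L^{C+(1-c)j}$ for some $c>0$ and all $j$. By Poisson summation,
\begin{equation}\label{poisson}
L^{-d}\sum_{\Z_L^d}f-\int_{\R^d}f\quad\text{is negligible.}
\end{equation}
We apply this to functions that vary on the scale $\mu$, multiplied by phases $e^{it\omega(k)}$ with $|t|\le T$ and $|k|\gtrsim\mu$. Each derivative then costs at most $T\mu^{\sigma-1}\le L^{1-\sigma/3}$.

\subsection{Time integrals}
For a function $f$ on $[0,T]^d$, let $\|f\|_{\A}$ be the infimum of the constants $M$ with the following property. On each of the $d!$ simplices given by an ordering of the variables, $f(t)=\int e^{ic\cdot t}d\varrho(c)$ for some measure $\varrho$ of total variation at most $M$.

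This norm is submultiplicative and dominates the supremum. For a Schwartz function $\psi$ we have $\|\psi((t_1-t_2)/\ell)\|_\A\lesssim1$, uniformly in $\ell$. Integrating one variable between two others costs a factor $O(T)$. A smooth function that is negligible together with all its derivatives has negligible norm.

\begin{lemma}\label{lem:time}
Fix an ordering of finitely many time variables, and a set $I$ of them that contains neither the first nor the last. Let $(\Xi,d\xi)$ be a measure space. For $v\in I$, let $\Omega_v$ be a function on $\Xi$ with values in an interval of length at most $L^C$. Then
\[
\int_\Xi\Big\|\int e^{i\sum_{v\in I}\Omega_v(\xi)t_v}dt_I\Big\|_\A d\xi\prec T^{|I|}\sup_{c\in\R^I}\big|\{\xi:|\Omega_v(\xi)-c_v|\le T^{-1}\text{ for all }v\in I\}\big|,
\]
where the inner integral is taken over the times compatible with the ordering.
\end{lemma}

\begin{proof}
The inner integral factors over runs $a<t_1<\dots<t_r<b$ of consecutive integrated variables. Put $q_j=\Omega_j+\dots+\Omega_r$ and $q_{r+1}=0$. The resolvent identity used in \cite{EY00,LS11} gives, for one run, the value
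\[
\frac{e^{iaq_1+(b-a)/T}}{2\pi}\int_\R e^{ix(b-a)}\prod_{j=1}^{r+1}\frac1{T^{-1}+i(x-q_j)}\,dx .
\]
Its norm is $\lesssim\int\prod_j(T^{-1}+|x-q_j|)^{-1}dx$. Split $\Xi$ according to the intervals of length $T^{-1}$ that contain the $q_j$. Each piece determines all the $\Omega_v$ up to $O(T^{-1})$. For fixed $x$ and $j\le r$, the sum of $(T^{-1}+|x-q_j|)^{-1}$ over the intervals is $\prec T(1+L^{-C}|x-q_j^0|)^{-1}$, where $q_j^0$ is any value of $q_j$. The remaining integral against $(T^{-1}+|x|)^{-1}dx$ costs a logarithm.
\end{proof}

We call $|\Omega_v-c_v|\le T^{-1}$ the \emph{resonance condition} at $v$.

\subsection{Disjoint branchings}
We use the following theorem of Edmonds, stated with all arcs reversed.

\begin{theorem}[\cite{Edm73}]\label{thm:edmonds}
Let $R_1,R_2$ be nonempty sets of nodes in a finite directed multigraph. Suppose that at least $\#\{i:\X\cap R_i=\emptyset\}$ arcs leave each nonempty set $\X$ of nodes. Then there are disjoint sets of arcs $\B_1,\B_2$ such that each node outside $R_i$ has exactly one outgoing arc in $\B_i$, the nodes of $R_i$ have none, and following the arcs of $\B_i$ leads to $R_i$.
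\end{theorem}

\section{Diagram Expansions}\label{sec:graphs}

\subsection{First reductions}
The mass is conserved. Multiplying $u$ by $e^{2i\alpha t\|u\|_2^2/L}$, we may therefore replace \eqref{MMT} by
\begin{equation}\label{wick}
i\partial_tu=|\nabla|^\sigma u+\alpha\N(u),\qquad\N(u)=\big(|u|^2-2L^{-1}\|u\|_2^2\big)u .
\end{equation}
Let $u^{(m)}$ be the coefficient of $\alpha^m$ in the solution. Then $W_m=\sum_{m_1+m_2=m}\E u_k^{(m_1)}\overline{u_k^{(m_2)}}$.

The \emph{gaps} of a quadruple $k_1-k_2+k_3=k_4$ are $h=k_1-k_2$ and $h'=k_3-k_2$. The symbol of $\N$ is
\[
1-1_{h=0}-1_{h'=0}=r+\chi_\mu(h)1_{h\ne0}+\chi_\mu(h')1_{h'\ne0},\qquad r=1-\chi_\mu(h)-\chi_\mu(h').
\]
Thus $\N(u)=\N_r(u)+2(\mathsf P|u|^2)u$, where $\N_r$ has symbol $r$ and $\mathsf P$ is the multiplier $\chi_\mu(h)1_{h\ne0}$. Note that
\begin{equation}\label{rsupp}
\text{on the support of $r$, if one gap is less than $\mu$ in size, the other is at most $2\mu$.}
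\end{equation}

\subsection{Graphs and amplitudes}
We use the classical diagram technique with response and correlation lines \cite{Wy61}, in the following form.

\begin{definition}
A \emph{graph of type $(m,p)$} has a root, $m$ labelled \emph{interactions} and $p$ labelled \emph{external receivers}. Each interaction is either a \emph{regular vertex} or a \emph{link}. A link consists of two vertices, its \emph{emitter} and its \emph{receiver}. A regular vertex has four slots with signs $+,-,+,-$. Every other vertex has two slots with signs $+,-$. The slots are matched into \emph{edges}, each joining a $+$ slot to a $-$ slot. Links are not edges.
\end{definition}

Fix an initial time $s$ and a time $t$ for the root. Fix times $s_j\in[s,t]$ and \emph{transfers} $h_j\in\Z_L$, $|h_j|\le2\mu$, for the external receivers. Each interaction has a time in $[s,t]$. Each link has a transfer $h\in\Z_L$, and each edge $e$ has a frequency $k_e\in\Z_L$.

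The signed sum of the frequencies is $0$ at a regular vertex, $h$ at an emitter, and $-h$ or $-h_j$ at a receiver. At the root, the $-$ slot has frequency $k$ and the $+$ slot has frequency $k+\sum h_j$.

Finally, each regular vertex and each receiver \emph{chooses} one of its slots. The edge at this slot must lead to a vertex with a strictly larger time. We form the product of the following factors:
\begin{itemize}
\item $r/(2L)$ for each regular vertex, and $2\chi_\mu(h)1_{h\ne0}/L$ for each link;
\item $\pm i$ for each chosen slot of sign $\pm$, and $n(k_e)$ for each edge that is not chosen;
\item $e^{-i\omega(k_e)(t_+-t_-)}$ for each edge, where $t_\pm$ are the times at its two slots.
\end{itemize}
The \emph{amplitude} is obtained by summing over frequencies, transfers of links and choices, integrating over the times of the interactions, and dividing by $m!$.

For data with spectrum $n$, the coefficient $W_m(t,k)$ is the sum of the amplitudes of all graphs of type $(m,0)$ with $s=0$. Indeed, slots of sign $+$ and $-$ stand for factors $u_k$ and $\overline{u_k}$. A Duhamel iteration replaces $u_k$ by $-i$ times the derivative in $\overline{u_k}$ of $\frac1{2L}\sum r\,u_{k_1}\overline{u_{k_2}}u_{k_3}\overline{u_{k_4}}$, or of $\int U|u|^2$ with $U=2\mathsf P|u|^2$ held fixed. The differentiated factor is the chosen slot, and Wick's theorem pairs the remaining slots.

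Start from any vertex, follow the chosen edges, and pass from each emitter to its receiver. This \emph{chain} moves forward in time and ends at the root. The term $\E u_k^{(m_1)}\overline{u_k^{(m_2)}}$ consists of the choices for which exactly $m_1$ interactions have a chain that arrives at the $+$ slot of the root. The frequencies of chosen edges are bounded sums of the other frequencies and of transfers. So all frequencies are $\prec1$ when $n$ is admissible.

\subsection{Statement of the main estimate}
The \emph{components} of a graph are its connected components with respect to edges. They are the nodes of a directed multigraph whose arcs are the links, directed from emitter to receiver. For a nonempty set $\X$ of nodes, let
\[
\out(\X)=\#\{\text{links leaving }\X\}+1_{\{\X\text{ contains the root}\}} .
\]
Since chains end at the root, only graphs with $\out(\X)\ge1$ for all $\X$ contribute, and we consider only those.

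\begin{definition}
A \emph{cluster} is a set $\X$ with $\out(\X)=1$. A graph is \emph{primitive} if its only cluster is the set of all nodes. We denote by $P_{m,p}[n]$ the sum of the amplitudes of all primitive graphs of type $(m,p)$.
\end{definition}

We measure amplitudes in the norm $\|P\|=L^{-1}\sum_k\|P(\cdot,k)\|_\A$. Here the time variables are $s,t,s_1,\dots,s_p$, and $P=0$ unless $s\le s_j\le t$ for all $j$. All estimates are uniform in the $h_j$.

\begin{proposition}\label{prop:main}
Let $n$ be admissible and $m+p\ge1$. Then
\[
\Big\|P_{m,p}[n](s,\cdot)-4\pi\int_s^t\mathrm dP_{m-2,p}[n][\K(n)](s',\cdot)\,ds'\Big\|\prec T^{(m-1)/2},
\]
where the integral is absent if $m<2$.
\end{proposition}

We have $P_{0,0}=n$, and $\K(n)$ is admissible by Lemma \ref{lem:K} below. Induction on $m$ therefore gives the following.

\begin{corollary}\label{cor:main}
If $p\ge1$ or $m$ is odd, then $\|P_{m,p}\|\prec T^{(m-1)/2}$. Moreover,
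\[
\Big\|P_{2j,0}-\frac{(4\pi(t-s))^j}{j!}\K_j(n)\Big\|\prec T^{j-1/2}.
\]
\end{corollary}

\section{Collection of Necessary Estimates}\label{sec:est}

\subsection{The counting estimates}
Let $\nu=\omega'$ be the group velocity. For two frequencies put $\delta_{ab}=\min\{1,|\nu(k_a)-\nu(k_b)|\}$, where the difference is read as $\infty$ if $k_ak_b=0$. For frequencies of size $\prec1$ we have $\delta_{ab}\succ|k_a-k_b|$.

\begin{lemma}\label{lem:count}
Let all frequencies be $\prec1$. Consider the pairs $(k_a,k_b)\in\Z_L^2$ with $k_a\pm k_b$ given and $|\omega(k_a)\pm\omega(k_b)-c|\le T^{-1}$, with the same sign in both places. The following hold uniformly in $c$.
\begin{enumerate}
\item[(a)] The number of pairs with $|\nu(k_a)-\nu(k_b)|\ge\delta$ is $\lesssim1+L/(T\delta)$. In particular, for the sign $-$ the number of pairs is $\prec L/(T|k_a-k_b|)$, and for the sign $+$ it is $\prec L\mu$.
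\item[(b)] For $\mu\le\lambda\le1$, the sum of $\min\{1,\lambda|\nu(k_a)-\nu(k_b)|\}$ over all pairs is $\prec\lambda L/T$.
\item[(c)] If one frequency of a quadruple $k_1-k_2+k_3=k_4$ is given, the number of quadruples with $|\Omega-c|\le T^{-1}$ is $\prec L^2/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs form a one-parameter family, along which the phase has derivative $\nu(k_a)-\nu(k_b)$. Since $\omega''=\sigma(\sigma-1)|k|^{\sigma-2}$, this derivative is monotone on $O(1)$ intervals that cover the family. This gives (a). For the sign $+$, we count separately the pairs with $|k_a-k_b|\le\mu$.

Part (b) follows from (a) by dyadic decomposition, since $\lambda L/T\ge1$. For (c), choose a gap $h$, bound the remaining choices by $\min\{L,L/(T|h|)\}$, and sum over $h$.
\end{proof}

The same proof applies when some of the lattice sums are replaced by integrals with the corresponding normalization. The next lemma counts by cycle rank, as in \cite{DH23a}.

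\begin{lemma}\label{lem:comp}
Fix all transfers, and fix the frequencies of a nonempty set of edges in a component. Suppose that the other edges of the component form a graph of cycle rank $q$. Then the number of ways to choose their frequencies, subject to \eqref{rsupp} and to the resonance conditions at regular vertices, is $\prec(L\mu)^q$. If the resonance condition at one regular vertex is dropped, the bound is multiplied by $\mu^{-1}$.
\end{lemma}

\begin{proof}
Call an edge unknown until its frequency is fixed. The frequency of a bridge of the unknown graph is determined by the conservation laws, so we may fix it at no cost.

Suppose that no bridge is left but some edge is unknown. Then some vertex has both known and unknown slots. It is regular and has two or three unknown slots, and we fix them all. With three unknown slots, the cycle rank drops by two and the cost is $L^2/T=(L\mu)^2$. With two, the rank drops by one and the cost is $L\mu$. This follows from Lemma \ref{lem:count}(a), unless the two slots have opposite signs and their gap is less than $\mu$. In that case it follows from \eqref{rsupp}. Repeating these steps proves the first claim.

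If the condition at $w$ is dropped, we use $w$ only when no other vertex is available. Then all other vertices have even degree in the unknown graph, and hence so does $w$. So $w$ has two unknown slots, and the trivial bound $L$ loses $\mu^{-1}$.
\end{proof}

A component has no bridges. After one of its edges is fixed, $q$ therefore equals the number of its regular vertices.

In Section \ref{sec:thm2} some nodes will be \emph{blocks} instead of components. A block of order $m'$ has some incoming links, and it either has one outgoing link or contains the root. It contributes a function of the times and transfers of these links (and of $t$ and $k$ if it contains the root). The norm of this function in $\A$, summed over $k$ in the second case, is $\prec L\mu T^{m'/2}$. Below, $m$ is the number of interactions plus the orders of the blocks.

\begin{lemma}[The standard count]\label{lem:std}
Let $R$ be a set of nodes that meets every cluster, contains all blocks, and contains at most one component. For any fixed choices of slots, the amplitude has norm $\prec T^{m/2}$. If $R$ contains no component, the norm is $\prec\mu T^{m/2}$. If $R$ contains the component of the root, the bound $T^{m/2}$ holds for each $k$.
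\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:edmonds} with $R_1$ the node of the root and $R_2=R$. If there are blocks, fix the transfers and write each block as a superposition of exponentials on each simplex. By Lemma \ref{lem:time}, we must count frequencies subject to one resonance condition per interaction, with a factor $T/L$ per interaction. We count in the following order.

First choose the transfers of the links outside the spanning tree $\B_1$. They determine the transfers in $\B_1$, since the transfers balance at each node. If $R$ contains a component, choose the frequency of any one of its edges, called the \emph{starting edge}, and apply Lemma \ref{lem:comp}.

Then treat the other components in order of their distance to $R$ in $\B_2$. Each of them has an outgoing link in $\B_2$ whose receiver lies in a node that is already treated. The resonance condition of this link leaves $\prec L/(T|h|)$ values for the frequency at the emitter, and we again apply Lemma \ref{lem:comp}.

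The resulting factors, including the sums over transfers, are:
\begin{center}
\begin{tabular}{ll}
a regular vertex, or a link outside $\B_1\cup\B_2$: & $(T/L)\,L\mu=T^{1/2}$;\\
a link in $\B_1$: & $T/L=T^{1/2}(L\mu)^{-1}$;\\
a link in $\B_2$: & $(T/L)\sum_{h\ne0}L/(T|h|)\prec T^{1/2}L\mu$;\\
a block of order $m'$: & $T^{m'/2}L\mu$;\\
the starting edge, if there is one: & $L$.
\end{tabular}
\end{center}
The norm has an additional factor $L^{-1}$. Since $|\B_2|-|\B_1|=1-|R|$, the product is $T^{m/2}$ if $R$ contains a component, and $\mu T^{m/2}$ otherwise. For the last claim, start at the edge of the root with frequency $k$.
\end{proof}

We record one consequence of the proof. If the amplitude carries a weight $a(k_e)$ on an edge of the component in $R$, we may start at that edge and gain the factor $\|a\|_{\ell^1}$, the norm being taken over $|k_e|\prec1$.

\subsection{The collision factor}
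Fix $k_4$ and use $(k_1,k_3)$ as coordinates. Put
\[
\uk=\min\{|k_1|,|k_2|,|k_3|\},\qquad\hat h=\min\{|h|,|h'|\},\qquad X=(X_1,X_3)=\frac{\nabla\Omega}{|\nabla\Omega|^2},
\]
and $X_2=X_1+X_3$. For a constant $A\ge4$, let
\[
\theta=\prod_{x\in\{k_1,k_2,k_3,h,h'\}}\big(1-\chi_\mu(x/A)\big).
\]

\begin{lemma}\label{lem:Delta}
Let $n$ be admissible. For every partition $\{a,b\},\{c,d\}$ of $\{1,2,3,4\}$,
\begin{equation}\label{D1}
|\Delta|\prec\delta_{ab}+\delta_{cd},\qquad|\Delta|\prec\min\{1,\hat h/\uk\}.
\end{equation}
Moreover,
\begin{equation}\label{D2}
|\Delta X|\prec\uk^{1-\sigma}\min\{1,\hat h/\uk\},\qquad|\dv(\Delta X)|+|\dv(\theta\Delta X)|\prec\uk^{-\sigma}.
\end{equation}
In particular, on the support of $1-\theta$,
\begin{equation}\label{D3}
|\Delta|\prec\min\{1,\mu/\uk\},\qquad|\Delta|\prec\mu^{1-\sigma}|\nabla\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
Since $|n'|\prec|k|^{-1}\prec|\nu'|$, we have $|n_a-n_b|\prec\delta_{ab}$. Now write
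\[
\Delta=n_3n_4(n_1-n_2)+n_1n_2(n_3-n_4).
\]
This identity, and the one obtained by exchanging $1$ and $3$, give \eqref{D1} except for the partition $\{1,3\},\{2,4\}$.

For that partition we may assume $k_1k_3>0$ and $k_2k_4>0$, since otherwise $\delta_{13}+\delta_{24}\succ1$. The common midpoint $K$ of the two pairs then satisfies $|n_j-n(K)|\prec\delta_{13}+\delta_{24}$ for all $j$. The bound follows because $\Delta$ vanishes when the $n_j$ are equal.

For \eqref{D2}, note that $\nabla\Omega=(\nu(k_1)-\nu(k_2),\nu(k_3)-\nu(k_2))$, and put $\rho=|h|+|h'|$. If $\rho\ge|k_2|/4$, then
\[
|\nabla\Omega|\gtrsim\uk^{\sigma-1},\qquad|\nabla^2\Omega|\lesssim\uk^{\sigma-2},\qquad|\nabla\Delta|\prec\uk^{-1}.
\]
If $\rho\le|k_2|/4$, all four frequencies are comparable to $k_2$, and $\Delta$ vanishes for $hh'=0$. Hence
\[
|\nabla\Omega|\sim\rho\uk^{\sigma-2},\qquad|\nabla^2\Omega|\lesssim\uk^{\sigma-2},\qquad|\Delta|\prec|hh'|\uk^{-2},\qquad|\nabla\Delta|\prec\rho\uk^{-2}.
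\]
In both cases we obtain the bounds on $\Delta X$ and $\dv(\Delta X)$. On the support of $1-\theta$ we have $\uk\lesssim\mu$ or $\hat h\lesssim\mu$, and $|\nabla\theta|\lesssim\mu^{-1}$. This gives the remaining claims.
\end{proof}

\begin{lemma}\label{lem:K}
\textup{(a)} For $n\in\mathcal S_0$, the image of $\Delta\,dk_1dk_3$ under $\Omega$ has a continuous density $M_k$, where $k=k_4$. The formula $\K(n)(k)=M_k(0)$ defines a continuous cubic map on $\mathcal S_0$ that preserves admissibility.

\textup{(b)} Let $n$ be admissible, let $\zeta=r^2$ or $\zeta=1$, and put
\[
I^\pm(t,k)=\frac2{L^2}\sum_{k_1,k_3}\zeta\,\Delta\int_0^t(t-\ell)e^{\pm i\ell\Omega}d\ell .
\]
Then $I^\pm=t\,(2\pi\K(n)\pm i\Lambda)+F^\pm$ for a real function $\Lambda(k)$. The remainder satisfies $\|F^\pm(\cdot,k)\|_\A\le a(k)$, where
\[
\|a\|_{\ell^1}\prec T^{1/2},\qquad\sup_ka(k)\prec T^{(1+\sigma)/2}.
\]
\end{lemma}

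\begin{proof}
(a) Let $n$ be admissible. Integrate by parts with the cutoff $\theta$, and let its scale tend to zero. By \eqref{D2}, the derivative $M_k'$ is the image under $\Omega$ of the integrable function $\dv(\Delta X)$. So $M_k$ is continuous, $|M_k|\prec1$, and
\[
|M_k(\lambda)-M_k(0)|\prec b_k(\lambda):=\int_{|\Omega|\le|\lambda|}\uk^{-\sigma}dk_1dk_3,
\]
where the integral is taken over frequencies $\prec1$.

The constants here are polynomial in the radius of the support of $n$, and cubic in finitely many seminorms. The support of $\K(n)$ has at most three times that radius. Dyadic decomposition and polarization therefore extend the bounds to $\mathcal S_0$. Finally, $\K(n)(\lambda k)=\lambda^{2-\sigma}\K(n(\lambda\cdot))(k)$ for $\lambda>0$. Hence
\[
k\partial_k\K(n)=(2-\sigma)\K(n)+\mathrm d\K(n)[k\partial_kn],
\]
and iteration bounds all the derivatives $(k\partial_k)^j\K(n)$.

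(b) Put $g(t,\lambda)=\int_0^t(t-\ell)e^{i\ell\lambda}d\ell$. Then $\|g\|_\A\lesssim T\min\{T,|\lambda|^{-1}\}$, and
\begin{equation}\label{gsplit}
g=it\lambda^{-1}1_{|\lambda|>1/T}+g_1,\qquad\|g_1\|_\A\lesssim\min\{T^2,\lambda^{-2}\}.
\end{equation}
Consider
\[
L^{-2}\sum_{k_1,k_3}(1-\theta)|\Delta|1_{|\Omega-c|\le1/T}.
\]
It is $\prec\mu/T$ in $\ell^1$, by the first bound in \eqref{D3} and Lemma \ref{lem:count}(c). It is $\prec\mu^{1-\sigma}/T$ for each $k$, by the second bound in \eqref{D3} and Lemma \ref{lem:count}(b). The same holds for the corresponding integral.

Since $\zeta=1$ on the support of $\theta$, we may replace $\zeta$ by $\theta$, pass to an integral by \eqref{poisson}, and remove $\theta$ again. The errors are $\prec T\mu$ in $\ell^1$ and $\prec T\mu^{1-\sigma}$ for each $k$, as required. We are left with $2\int M_k(\lambda)g(t,\pm\lambda)\,d\lambda$.

By Lemma \ref{lem:count}(c), $b_k(\lambda)\prec|\lambda|+T^{-1}$ in $\ell^1$. Splitting the integral at $\uk=|\lambda|+T^{-1}$ also gives $b_k(\lambda)\prec(|\lambda|+T^{-1})^{1-\sigma}$ for each $k$. By \eqref{gsplit}, the part $M_k-M_k(0)\chi$ thus contributes a term $\pm it\Lambda$, and an error that is $\prec1$ in $\ell^1$ and $\prec T^\sigma$ for each $k$. Finally, $\int\chi(\lambda)g(t,\pm\lambda)d\lambda-\pi t$ is a constant plus a Schwartz function on $t\ge0$.
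\end{proof}

\section{The Cancellation in Primitive Graphs}\label{sec:cancel}

In this section we prove Proposition \ref{prop:main}.

\subsection{The earliest vertex}
Split the amplitude of a primitive graph according to the regular vertex or receiver $v$ that has the smallest time. Let $C$ be the component of $v$. Since the graph is primitive, Lemma \ref{lem:std} applies with $R=\{C\}$ and gives $T^{m/2}$ for any starting edge in $C$. We have to gain a factor $\mu$.

No other vertex can choose an edge that ends at $v$. So we fix the choices of the other vertices and sum over the choice of $v$.

Suppose first that $v$ is a receiver. If both of its edges lead to later vertices, the sum gives the factor $\pm i(n(k_e+h)-n(k_e))$ with $|h|\le2\mu$. Its $\ell^1$ norm is $\prec\mu$, and we start at this edge.

If exactly one edge of $v$ leads to a later vertex, the other edge joins $v$ to its own emitter. Exchange the roles of emitter and receiver. The graph remains primitive, because the link is a loop at $C$. The two outer edges have equal frequencies and meet slots of opposite signs. So the two contributions are opposite and cancel. If no edge of $v$ leads to a later vertex, there is no contribution.

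Suppose from now on that $v$ is regular. If an edge joins $v$ to itself, the sum over the choice of $v$ vanishes. Otherwise this sum, together with the factors $n$ on the four edges at $v$, equals $-i\Delta$.

\begin{lemma}\label{lem:dich}
One of the following holds.
\begin{enumerate}
\item[(i)] The slots of $v$ form two pairs that are joined by paths in $C$ with no common vertex other than $v$.
\item[(ii)] There is a regular vertex $v'$ such that removing $v$ and $v'$ splits $C$ into four connected pieces $\Lc_1,\dots,\Lc_4$. Each piece is attached by one edge to $v$ and by one edge to $v'$, and it may be a single edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove $v$ and keep its four edges as pendant edges. All degrees are even, so each connected piece contains an even number of pendant edges. If there are two pieces, (i) holds.

Otherwise, take a minimal tree that contains the four pendant edges. If it has two branch points, (i) holds. If not, it is a star with some centre $v'$. Suppose that two arms of the star can be joined without using $v'$. A shortest path between two different arms avoids the other two arms, and these are joined through $v'$. So (i) holds again. In the remaining case (ii) holds.
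\end{proof}

In case (ii) we call the $\Lc_j$ \emph{lines}. Replace the node $C$ by its four lines in the directed graph. A line \emph{escapes} if it contains the root, or if a directed path leads from it to the node of the root. At least one line escapes. We distinguish four cases.

\subsection{Two disjoint paths}
Assume (i), with pairs $\{a,b\}$ and $\{c,d\}$. By \eqref{D1} and symmetry we may replace $|\Delta|$ by $\delta_{cd}$. Start at the edge of the slot $a$, and apply the steps in the proof of Lemma \ref{lem:comp} to the vertices on the path from $a$ to $b$.

The edges of the other path form a cycle through $v$ that contains none of these vertices. So they remain unknown. We thus reach $v$ with exactly two unknown slots. By Lemma \ref{lem:count}(b) this step costs $L/T$ instead of $L\mu$, and we gain $\mu$.

\subsection{Two escaping lines}
Assume (ii), and that at least two lines escape. Let $\Lc_a$ be one of them. Regard $\Lc_a$ and the rest $C'$ of $C$ as two separate nodes. Both reach the root. Hence $\out(\X)\ge1$ for all $\X$, and $\out(\X)\ge2$ if $\X$ contains neither of them. Apply Theorem \ref{thm:edmonds} with $R_2=\{\Lc_a,C'\}$.

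The tree $\B_1$ now has one more link than in the standard count. Its transfers are determined by the other transfers and by the total transfer $\eta$ that enters $\Lc_a$. When $\eta$ varies, only the transfers on the path of $\B_1$ between $\Lc_a$ and $C'$ change. This path ends on some line $\Lc_b$. The total transfers that enter the other two lines $\Lc_c,\Lc_d$ do not depend on $\eta$.

Let $k_j$ and $k_j'$ be the frequencies of $\Lc_j$ at $v$ and at $v'$. Then $k_j'-k_j=O(\mu)$. This difference is fixed for $j=c,d$, and for $j=a$ it determines $\eta$. There are no blocks, so we may include the transfers among the variables of Lemma \ref{lem:time}. We claim that, under the resonance conditions at $v$ and $v'$,
\begin{equation}\label{twolines}
\sum_{\eta,\,k_1,\dots,k_4}|\Delta|\prec L^4T^{-2}.
\end{equation}

Use $|\Delta|\prec\delta_{ab}+\delta_{cd}$. For the term $\delta_{ab}$, first choose the quadruple at $v'$, in $\prec L^3/T$ ways. This fixes $k_c$ and $k_d$. The weighted sum over $(k_a,k_b)$ at $v$ is then $\prec L/T$, by Lemma \ref{lem:count}(b).

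For the term $\delta_{cd}$, first choose $k_a$ and $k_b$. The weighted sum over $(k_c,k_d)$ is $\prec L/T$, and it fixes $k_c'$ and $k_d'$. By Lemma \ref{lem:count}(a) at $v'$, the number of pairs $(k_a',k_b')$ is then
\[
\prec\min\{L\mu,\ L/(T|k_a-k_b|)\}.
\]
The sum of this quantity over $k_a,k_b$ is $\prec L^3/T$. This proves \eqref{twolines}.

The interiors of the lines and the other components are counted as before. In the standard count, the starting edge, the vertices $v$ and $v'$, and the transfer of one additional link cost $L\cdot(L\mu)^2\cdot L\mu=L^4\mu^3$. By \eqref{twolines} they now cost $L^4\mu^4$, so we gain $\mu$.

\subsection{One escaping line}\label{sec:scaling}
Assume (ii), and that only $\Lc_4$ escapes. Number the other lines so that $k_1-k_2+k_3=k_4$ at $v$. In this subsection we assume that $\Lc=\Lc_1\cup\Lc_2\cup\Lc_3$ contains at least one vertex.

The chain of a vertex $w\in\Lc$ cannot pass through $v$, which is the earliest vertex. It must pass through $v'$, since otherwise the line of $w$ would escape. With $\ell=t_{v'}-t_v$, we therefore have
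\begin{equation}\label{window}
0\le t_w-t_v\le\ell\qquad\text{for all }w\in\Lc .
\end{equation}

\emph{Step 1: cutoffs.} Fix all transfers. On each line $\Lc_j\subset\Lc$, choose a solution $(p_e)$ of the conservation laws that vanishes on the edge at $v$ and satisfies $|p_e|\lesssim\mu$. Take $A$ so large that $|p_e|\le A\mu/4$. Insert the factor $\theta$ at $v$, and the factor $1-\chi_\mu(k_e/A)$ for every edge $e$ of $\Lc$.

The error carries the weight $\min\{1,\mu/|k_e|\}$ on some edge $e$ of $\Lc$, by \eqref{D3}. Starting at that edge gains $\mu$. On the remaining region $r=1$ at $v$ and at $v'$, and
\[
k_*:=\min_{e\in\Lc}|k_e|\ge A\mu .
\]

\emph{Step 2: the scaling vector field.} Fix also the frequencies outside $\Lc$. The free frequencies are $k_1$, $k_3$ and the loop frequencies inside the three lines. On $\Lc_j$, the differences $k_e-p_e$ solve the homogeneous conservation laws, and they equal $k_j$ on both end edges. Let $Y_j$ be the vector field with $Y_jk_e=k_e-p_e$ on $\Lc_j$, and put
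\[
Z_j=Y_j-\sigma\sum_{w\in\Lc_j\text{ regular}}(t_w-t_v)\partial_{t_w},\qquad Z=\sum_{j=1}^3\frac{X_j}{k_j}Z_j .
\]
The field $Z$ moves both end frequencies of $\Lc_j$ at speed $X_j$. Hence it preserves all conservation laws.

The phase of the edges of $\Lc_j$ is
\[
\Phi_j=\sum_{w\in\Lc_j}(t_w-t_v)\Omega_w\pm\ell\,\omega(k_j'),
\]
where $\Omega_w$ is the signed sum of $\omega(k_e)$ over the slots of $w$. By homogeneity, $Y_j\omega(k_e)=\sigma\omega(k_e)-p_e\nu(k_e)$. For regular $w$, the resulting term $\sigma(t_w-t_v)\Omega_w$ is cancelled by the time derivative in $Z_j$. For an emitter or receiver, $|\Omega_w|\lesssim\mu k_*^{\sigma-1}$. Also $\sigma\omega(k_j')=k_j\nu(k_j)+O(\mu k_*^{\sigma-1})$. Therefore
\[
Z_j\Phi_j=\pm\ell\,k_j\nu(k_j)+\sum_{w\in\Lc_j\cup\{v'\}}(t_w-t_v)b_{j,w},\qquad|b_{j,w}|\lesssim\mu k_*^{\sigma-1},
\]
where $b_{j,w}$ depends only on the frequencies and transfers. The signs alternate in $j$, and $X\cdot\nabla\Omega=1$. So the total phase $\Phi$ satisfies
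\[
Z\Phi=\pm\ell+E,\qquad E=\sum_{j,w}\frac{X_j}{k_j}(t_w-t_v)b_{j,w}.
\]

\emph{Step 3: integration by parts.} Split $\ell$ smoothly into the range $\ell\lesssim1$ and dyadic ranges $\ell\sim\ell_0$, $1\le\ell_0\le T$. In each dyadic range, write
\[
e^{i\Phi}=\pm\ell^{-1}\big(-iZe^{i\Phi}-Ee^{i\Phi}\big)
\]
and integrate by parts. In the frequency variables this is allowed up to a negligible error. Indeed, by \eqref{poisson} the lattice sum of a divergence is negligible, and so are its time derivatives.

By \eqref{window}, the factors $\ell_0/\ell$ and $(t_w-t_v)/\ell$, multiplied by the dyadic cutoff, agree on the domain of integration with functions of bounded norm in $\A$. These functions do not depend on the frequencies, so they only shift the constants in the resonance conditions. We obtain three kinds of terms.

(I) \emph{Derivatives of the amplitude.} The field $Y_j$ costs $O(1)$ or $\prec1$ when it acts on $n(k_e)$, on a cutoff in $k_e$, or on a symbol $r$ in $\Lc_j$. This is because it multiplies each frequency and each gap by a bounded factor, up to $O(\mu)$. The divergence of $Z$ equals $\dv X+O(|X|/\uk)$. By \eqref{D2}, these terms carry the weight $\ell_0^{-1}\uk^{-\sigma}$.

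(II) \emph{The term $E$.} By \eqref{D2}, it carries the weight $\uk^{-\sigma}\mu k_*^{\sigma-1}\le\mu/k_*$.

(III) \emph{Boundary terms.} They arise from the order relations that involve a regular vertex $w\in\Lc$. These relate $w$ to $v$ or to a neighbour $w'$. The field $Z$ is tangent to $\{t_w=t_v\}$, and to $\{t_w=t_{w'}\}$ if $w'$ is a regular vertex of the same line. So $w'$ is an emitter, a receiver or $v'$. Such a term has $t_w=t_{w'}$, one time integral fewer, and the weight $\uk^{-\sigma}$.

\emph{Step 4: counting.} For (II), start at the edge that realizes $k_*$. This gains $\mu$.

For (I) and (III), start at the edge of $v$ that realizes $\uk$. The weight $\uk^{-\sigma}$ then costs $\prec1$. Next fix the other three edges at $v$ by Lemma \ref{lem:count}(c). This determines the four edges at $v'$, so the resonance condition at $v'$ is not needed.

We also use the following observation. The resonance condition of a link is needed only to enter the component of its emitter, which happens after $C$ has been counted. So it may be changed by any function of the frequencies in $C$.

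In (III), the conditions at $w$ and $w'$ merge into one, or the condition at $w$ disappears if $w'$ is external. By the observation, the merged condition can serve as the condition at $w'$. Dropping the condition at $w$ costs $\mu^{-1}$, by Lemma \ref{lem:comp}. The missing time integral gains $T^{-1}$, so the total gain is $\mu$.

In (I), the factor $\ell_0^{-1}$ suffices if $\ell_0\ge\mu^{-1}$. Otherwise pick any vertex $w\in\Lc$. By \eqref{window} we may insert the factor
\[
\chi\Big(\frac{t_{v'}-t_w}{C\ell_0}\Big)=\int e^{iy(t_{v'}-t_w)}\varrho(y)\,dy,\qquad|\varrho(y)|\lesssim_B\ell_0\langle\ell_0y\rangle^{-B},
\]
where $C$ is a large constant. The range $|y|>L$ is negligible, and we include $y$ among the variables of Lemma \ref{lem:time}. The resonance condition at $v'$ confines $y$ to an interval of length $2/T$, which gains $\ell_0/T$.

If $w$ is external, nothing else changes. If $w$ belongs to a link, the sum of the conditions at $w$ and $v'$ does not involve $y$, and it serves as the condition of the link. If $w$ is regular, we drop its condition at the cost $\mu^{-1}$. In all cases the total gain is at least $\ell_0^{-1}\cdot\ell_0T^{-1}\cdot\mu^{-1}=\mu$.

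The range $\ell\lesssim1$ is treated by this last argument with $\ell_0=1$, without integration by parts.

\subsection{The bare collision}
There remain exactly the graphs in which $v$ is joined to a regular vertex $v'$ by three edges. The vertex $v'$ must choose its fourth edge, which leads to some vertex $w$. The fourth edges of $v$ and $v'$ have the same frequency.

Remove $v$ and $v'$, and join these two edges into one edge $e$. We obtain a primitive graph $G'$ of type $(m-2,p)$, with an edge $e$ that is not chosen and a distinguished end $w$ of $e$. Conversely, all such data arise from $8m(m-1)$ graphs, which differ in the labels and in the matching of slots.

Let $t_{\min}$ be the earliest time of a vertex of $G'$. The vertices $v$ and $v'$ replace the factor $n(k_e)$ by
\[
\frac2{L^2}\sum_{k_1,k_3}r^2\Delta\int_s^{t_{\min}}\!\!\int_{t_v}^{t_w}e^{\pm i(t_{v'}-t_v)\Omega}\,dt_{v'}dt_v=I^\pm(t_w-s,k_e)-I^\pm(t_w-t_{\min},k_e),
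\]
where $k_4=k_e$. The two ends of $e$ give opposite signs in $I^\pm$. Add their contributions and apply Lemma \ref{lem:K}(b). The terms with $\Lambda$ cancel, and the main term is
\[
4\pi(t_{\min}-s)\K(n)(k_e)=4\pi\int_s^t1_{s'<t_{\min}}\K(n)(k_e)\,ds'.
\]
The sum of this term over $G'$ and $e$ is the integral in Proposition \ref{prop:main}.

For the terms with $F^\pm$, fix $k_e$, expand $F^\pm(\cdot,k_e)$ in exponentials, and apply the standard count to $G'$ with starting edge $e$. This gives $\|a\|_{\ell^1}T^{(m-2)/2}\prec T^{(m-1)/2}$. Proposition \ref{prop:main} is proved. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

Let $n\ge0$ be admissible and $t\le T$, and consider graphs of type $(m,0)$. The function $\out$ is submodular and at least $1$. So two clusters that meet have a cluster as their intersection, and distinct minimal clusters are disjoint.

Consider a minimal cluster. Regard the emitter of its outgoing link as the root, unless it already contains the root. Regard the receivers of its incoming links as external. We obtain a primitive graph, of some type $(m',p)$.

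If $p=0$ and the cluster does not contain the root, its outgoing transfer is zero and the amplitude vanishes. If $p=0$ and the cluster contains the root, it is the whole graph, which is then primitive.

\subsection{Resummation}
Contract each minimal cluster to one node, and call the result the \emph{skeleton}. Every cluster of the skeleton contains a contracted node. Conversely, take a skeleton with this property, and fill its contracted nodes with arbitrary primitive graphs of the given types. The fillings are minimal clusters. There are no others, since any other would be disjoint from all of them.

The amplitude is a product of local factors. So the sum over all graphs with a given skeleton replaces each contracted node by $\sum_kP_{m',p}$, or by $P_{m',p}$ if it contains the root, up to a combinatorial constant. By Corollary \ref{cor:main}, contracted nodes with $p\ge1$ are blocks in the sense of Lemma \ref{lem:std}.

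Apply that lemma with $R$ the set of blocks. It shows that the graphs that are not primitive contribute $\prec T^{(m-1)/2}$ in $\ell^1$. Hence
\begin{equation}\label{WP}
\|W_m-P_{m,0}\|_{\ell^1}\prec T^{(m-1)/2}.
\end{equation}

\subsection{The pointwise bound}
Repeat the construction, but contract only the minimal clusters that do not contain the root. Let $R$ consist of the blocks and the component of the root. This set meets every cluster of the skeleton.

The chains of all vertices in a block pass through its outgoing link. So the choices outside the blocks and the orders of the blocks determine $m_1$ and $m_2$. The last part of Lemma \ref{lem:std} therefore gives
\begin{equation}\label{pointwise}
\sup_k\Big|\E u_k^{(m_1)}(t)\overline{u_k^{(m_2)}(t)}\Big|\prec T^{(m_1+m_2)/2},\qquad0\le t\le T .
\end{equation}

Now take $T=t$ and let $n$ be as in \eqref{trunc}. Replacing $\nin$ by $n$ changes $W_m$ by a negligible amount, since $W_m$ is a polynomial in the spectrum with a trivial bound that is polynomial in $L$. The same is true of $\K_j$, by Lemma \ref{lem:K}(a). Theorem \ref{thm2} follows from \eqref{WP}, \eqref{pointwise} and Corollary \ref{cor:main}. \qed

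\medskip
The lowest orders can be computed directly, without splitting the symbol. The sum over the choice of the earliest vertex gives $W_1=0$ and $W_2=I^++I^-$ with $\zeta=1$. By Lemma \ref{lem:K}(b),
\begin{equation}\label{W2}
\sup_k|W_2(t,k)-4\pi t\,\K(n)(k)|\prec t^{(1+\sigma)/2}.
\end{equation}

\section{Proof of the Main Result: Theorem \ref{thm1}}\label{sec:thm1}

\subsection{The approximate solution}
Let $T=T_*$, so that $\alpha T^{1/2}=L^{-\epsilon/2}$. Fix $N$ large in terms of $\epsilon$, $B$ and $J$. Let $z$ be the datum with coefficients $\chi(k/D)u_k(0)$. It has the spectrum $n$ of \eqref{trunc}. Put
\[
V=\sum_{m\le N}\alpha^mu^{(m)}(t;z),\qquad S_m(t)=\mathrm d_zu^{(m)}(t;z),\qquad S=\sum_{m\le N}\alpha^mS_m .
\]
The frequencies of $V$ are at most $D_0=2(2N+1)D$ in size. The real-linear operators $S_m$ change $|k|$ by at most $D_0$. Put $D_1=(D_0^\sigma+1)^{1/\sigma}$. Let $\Pi$ and $\Pi'$ be the projections on $|k|\le D_1+2D_0$ and on $|k|\le D_1+3D_0$.

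\begin{lemma}\label{lem:event}
There is an event $\mathcal G$, of probability at least $1-L^{-B}$, on which $\|u(0)-z\|_{H^1}$ is negligible and, for all $t\le T$ and $m\le N$,
\[
\|u^{(m)}(t)\|_{L^\infty}\prec T^{m/2},\qquad\|S_m(t)\Pi'\|_{L^2\to L^2}\prec L^{1/2}T^{m/2}.
\]
\end{lemma}

\begin{proof}
By translation invariance and \eqref{pointwise}, $\E|u^{(m)}(t,x)|^2\prec T^m$.

Let $y$ be an independent Gaussian field whose spectrum is admissible and equals $1$ on the frequencies of $\Pi'$. Apply \eqref{pointwise} to the data $z+\lambda y$, for finitely many real $\lambda$. Since $u^{(m)}$ is a polynomial in $\lambda$, we obtain $\E\|S_my\|_2^2\prec LT^m$. This bounds the second moment of the Hilbert--Schmidt norm of $S_m\Pi'$.

By hypercontractivity, a Gaussian polynomial of bounded degree is at most $(\log L)^C$ times its $L^2$ norm, except with probability $L^{-B'}$. Here $B'$ is arbitrary and $C$ depends on it. Apply this on a polynomially fine grid in $(t,x)$. The derivatives in $t$ and $x$ are bounded by powers of $L$, so the bounds extend to all points. The claim on $u(0)-z$ follows from the choice of $D$.
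\end{proof}

From now on we work on $\mathcal G$. The residual $\mathcal R=(i\partial_t-|\nabla|^\sigma)V-\alpha\N(V)$ consists of terms of order greater than $N$. Hence
\begin{equation}\label{res}
\|V\|_{W^{1,\infty}}\prec1,\qquad\|\mathcal R\|_{W^{1,\infty}}\prec L^{-N\epsilon/2},\qquad\|\mathrm d_z\mathcal R\,\Pi'\|_{L^2\to L^2}\prec L^{(1-N\epsilon)/2}.
\end{equation}

\subsection{The linearized equation}
\begin{lemma}\label{lem:lin}
Let $i\partial_tw=|\nabla|^\sigma w+\alpha\,\mathrm d\N(V)[w]+f$ on $[0,T']$, where $T'\le T$. For large $L$,
\[
\sup_{t\le T'}\|w(t)\|_{H^1}\le L^5\Big(\|w(0)\|_{H^1}+\int_0^{T'}\|f\|_{H^1}dt\Big).
\]
\end{lemma}

\begin{proof}
Put $\mathfrak m=\sup_t\|w\|_2$ and $\mathfrak f=\|w(0)\|_2+\int\|f\|_2\,dt$.

\emph{Low frequencies.} Equation \eqref{wick} is Hamiltonian for the form $\varpi(f,g)=\operatorname{Im}\int\bar fg$. So the linearized equation preserves $\varpi$. The function $S(t)y$ solves the linearized equation with the error $\mathrm d_z\mathcal R[y]$. For $y=\Pi'y$, Lemma \ref{lem:event} and \eqref{res} give
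\[
|\varpi(S(t)y,w(t))|\prec L^{1/2}\|y\|_2\big(\mathfrak f+TL^{-N\epsilon/2}\mathfrak m\big).
\]
Let $S_m^\dagger$ be the adjoint of $S_m$ with respect to $\varpi$. The flow of \eqref{wick} is symplectic and $S_0$ is unitary. Hence the formal series $\sum\alpha^mS_m^\dagger$ is a two-sided inverse of $\sum\alpha^mS_m$.

Given $\xi=\Pi\xi$, take $y=\sum_{m\le N}\alpha^mS_m^\dagger(t)\xi$. Then $y=\Pi'y$, and
\[
\|y\|_2\prec L^{1/2}\|\xi\|_2,\qquad\|S(t)y-\xi\|_2\prec L^{1-N\epsilon/2}\|\xi\|_2 .
\]
Since $\xi$ is arbitrary, we conclude that
\begin{equation}\label{low}
\|\Pi w(t)\|_2\prec L\mathfrak f+L^{2-N\epsilon/2}\mathfrak m .
\end{equation}

\emph{High frequencies.} We have
\[
\mathrm d\N(V)[w]=2\big(|V|^2-L^{-1}\|V\|_2^2\big)w+V^2\bar w-4L^{-1}\Big(\operatorname{Re}\int\bar Vw\Big)V .
\]
Put $w_>=1_{|k|>D_1}w$ and $Q(V,w)=\int V^2\bar w^2$. The first term does not change $\|w\|_2$, and so
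\[
\Big|\frac d{dt}\|w\|_2^2-2\alpha\operatorname{Im}Q(V,w_>)\Big|\prec\|\Pi w\|_2^2+\|f\|_2\|w\|_2 .
\]
Under the free flow, each Fourier term of $Q(V,w_>)$ oscillates like $e^{i\lambda t}$ with $\lambda\ge2$. Choose $\phi$ with $\int\langle s\rangle^2|\phi|\,ds<\infty$ and $\int\phi(s)e^{i\lambda s}ds=(i\lambda)^{-1}$ for $\lambda\ge1$. Define the correction
\[
\widetilde Q=\int\phi(s)\,Q\big(e^{-is|\nabla|^\sigma}V,e^{-is|\nabla|^\sigma}w_>\big)\,ds .
\]
On functions with frequencies at most $3D_0$, the operator $e^{-is|\nabla|^\sigma}$ has norm $\prec\langle s\rangle$ in $L^\infty$. Indeed, its smoothly truncated symbol obeys this bound in a Sobolev space of order greater than $\frac12$. The linear terms of the equations for $V$ and $w$ contribute exactly $Q(V,w_>)$ to $\frac d{dt}\widetilde Q$. Hence
\[
|\widetilde Q|\prec\|w\|_2^2,\qquad\Big|\frac d{dt}\widetilde Q-Q(V,w_>)\Big|\prec\alpha\|w\|_2^2+\|f\|_2\|w\|_2 .
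\]
Integrating in time gives
\[
\mathfrak m^2\prec\mathfrak f^2+\mathfrak f\,\mathfrak m+(\alpha+\alpha^2T)\mathfrak m^2+T\sup_t\|\Pi w\|_2^2 .
\]
Since $\alpha^2T=L^{-\epsilon}$, this and \eqref{low} give $\mathfrak m\le L^2\mathfrak f$.

Finally, $\partial_xw$ solves the same equation with forcing $\partial_xf+\alpha\,\mathrm d^2\N(V)[\partial_xV,w]$. The last term is $\prec\|w\|_2$ in $L^2$. A second application of the $L^2$ bound proves the lemma.
\end{proof}

\subsection{The derivation of the kinetic equation}
Equation \eqref{wick} is locally well posed in $H^1$, and smoothness persists while the $H^1$ norm is bounded. The difference $w=u-V$ solves the equation of Lemma \ref{lem:lin}. As long as $\|w\|_{H^1}\le1$, its forcing satisfies
\[
\|f\|_{H^1}\prec L^{(1-N\epsilon)/2}+\|w\|_{H^1}^2 .
\]
By a continuity argument the solution exists on $[0,T]$, and
\[
\sup_{t\le T}\|u-V\|_{H^1}\le L^{7-N\epsilon/2}.
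\]
Together with \eqref{res}, this gives the bound on $\|u\|_{L^\infty}$.

By \eqref{pointwise} and hypercontractivity, $\E|V_k|^4\prec1$. So the complement of $\mathcal G$ contributes $\prec L^{-B/2}$ to $\E|V_k|^2$. Using \eqref{pointwise} again for the terms of order greater than $N$, we obtain
\[
\E\big[1_{\mathcal G}|u_k(t)|^2\big]=\sum_{m\le N}\alpha^mW_m(t,k)+O(L^{-2}),
\]
both in $\ell^1$ and uniformly in $k$.

Now $W_0=n$, $W_1=0$, and $\alpha^mt^{(m-1)/2}\le\alpha^2t^{1/2}\sim\tau t^{-1/2}$ for $m\ge2$. Theorem \ref{thm2} therefore gives \eqref{app1}. For \eqref{app2}, use \eqref{W2} for $m=2$, and the pointwise bound $\alpha^m|W_m|\prec\tau^{3/2}$ for $m\ge3$. \qed

\section{The Case $\sigma\in(1,2]$}\label{sec:convex}

In this case we call $n$ admissible if it is supported in $|k|\prec1$ and $\partial_k^jn\prec1$ for all $j$. The function \eqref{trunc} has this property. Each derivative in \eqref{poisson} now costs $\prec T$.

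Since $\omega''\succ1$ on bounded frequencies, Lemmas \ref{lem:count}--\ref{lem:std} hold with the same proofs, and
\[
|\Omega|\succ|hh'|,\qquad|\nabla\Omega|\succ|h|+|h'|,\qquad|\nabla^2\Omega|\lesssim\uk^{\sigma-2}.
\]
The factor $\Delta$ is smooth and vanishes for $hh'=0$. Hence $|\Delta|\prec|hh'|$ and $|\nabla\Delta|\prec|h|+|h'|$. It follows that \eqref{D1} and the first bound in \eqref{D3} remain true, while \eqref{D2} is replaced by
\[
|\Delta X|\prec\hat h,\qquad|\dv(\theta\Delta X)|\prec\uk^{-1}.
\]

In Section \ref{sec:scaling} we now have $|b_{j,w}|\prec\mu$. The weights in (I), (II) and (III) become $\ell_0^{-1}\uk^{-1}$, $\mu\uk^{-1}$ and $\uk^{-1}$. Since $\uk\ge A\mu$, the factor $\uk^{-1}$ costs only a logarithm at the starting edge. So all three estimates are unchanged.

Finally, $|\Delta|\prec|\Omega|$, and so $\K=0$. Lemma \ref{lem:K}(b) holds with $a\prec1$, directly from \eqref{gsplit} and Lemma \ref{lem:count}(c). In particular the right side of \eqref{W2} becomes $1$. The rest of the proof is unchanged. This completes the proofs of Theorems \ref{thm1} and \ref{thm2}.

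\end{document}
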